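# The Gaiotto–Witten correspondence on the plane: Kapustin–Witten solutions, opers and the Bethe ansatz

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the static solutions of the Kapustin–Witten equations on $\mathbb R^3\times(0,\infty)$ with a Nahm pole and finitely many parallel knot strands. The result holds for every compact simple gauge group, every value of the Kapustin–Witten parameter and every complex symmetry breaking. Solutions correspond bijectively to opers with apparent singularities, as Gaiotto and Witten conjectured. For generic parameters, their number is the dimension of the tensor product of the representations of the Langlands dual group that label the strands. We also show that asymptotically static four-dimensional solutions on $S^1\times\mathbb R^2\times(0,\infty)$ are static.

## 1. Introduction

### 1.1 The problem and earlier results

Witten [W] proposed that the Jones polynomial counts solutions of the Kapustin–Witten equations. Gaiotto and Witten [GW] gave a physical derivation by stretching the knot into nearly parallel strands. Their derivation rests on a conjecture [GW, §§2–3]: solutions with parallel strands correspond to opers with apparent singularities, and hence to Bethe states of the Gaudin model. To obtain the Jones polynomial they need this conjecture with a nonzero twisting angle $\beta$ and nonzero complex symmetry breaking $c$.

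The best previous results are as follows.

* **On the plane, with $\beta=c=0$.** Witten [W] found the one-strand model solutions in rank one, and Mikhaylov [M] treated higher rank. In rank one, He and Mazzeo [HM1] constructed solutions with several strands. Taubes [T1, T2] analysed and constructed further families with one strand, and Dimakis [D2] treated nilpotent Higgs fields with several strands. Sun [S] constructed solutions with real symmetry breaking.
* **On compact surfaces.** He and Mazzeo proved the correspondence for $SU(n)$ when $\beta=0$ [HM1, HM2], and when $\beta\ne0$ and there are no knots [HM3]. The holomorphic side with knots is studied in [DDX].
* **With knots and $\beta\neq0$.** Dimakis [D1] constructed the one-strand model in rank one.

To my knowledge, existence on the plane was open for several strands with $\beta\neq0$, and for strands with $c\ne0$. This paper proves existence, uniqueness and completeness of the list of solutions for all $G$, $\beta$ and $c$.

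### 1.2 The equations

Let $G$ be a compact connected simple group with trivial centre. The Jones polynomial corresponds to $G=SO(3)$. Let $\mathfrak g$ be the complexified Lie algebra and $\mathbf G\subset SL(\mathfrak g)$ the complex adjoint group. Adjoints and norms refer to an invariant Hermitian product on $\mathfrak g$.

Fix a $*$-stable Cartan subalgebra $\mathfrak h$ and a Borel subgroup $\mathbf B=\mathbf T\mathbf N$, with Lie algebra $\mathfrak b$ and simple roots $\alpha_i$. Define $\rho\in\mathfrak h$ by $\alpha_i(\rho)=1$. Write $X_d$ for the component of $X\in\mathfrak g$ in the $d$-eigenspace of $\operatorname{ad}\rho$. Choose $f_i\in\mathfrak g_{-\alpha_i}$ so that $f=\sum f_i$ satisfies $[f^*,f]=2\rho$.

Use coordinates $x_1,x_2,x_3$ and $y>0$. Let $D_\mu=\partial_\mu+A_\mu$ be a $G$-connection, $\phi$ an adjoint-valued one-form, and $\mathcal F$ the curvature of $A+i\phi$. For $|\beta|<\pi/2$, the Kapustin–Witten equations are
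$$\mathcal F_{yk}=ie^{-3i\beta}\,\overline{\mathcal F_{ij}}\quad(ijk\text{ cyclic}),\qquad \sum_\mu[D_\mu,\phi_\mu]=0. \tag{1}$$
The bar is the conjugation fixing $\operatorname{Lie}G$. Every member of the Kapustin–Witten family occurs, and $\beta=0$ is the case in [T2].

Put $P_k=\cos\beta\,D_k-\sin\beta\,\phi_k$ and $Q_k=\sin\beta\,D_k+\cos\beta\,\phi_k$. With $W_k=P_k+iQ_k=e^{i\beta}(D_k+i\phi_k)$, the equations become
$$[D_y+i\phi_y,W_k]=i\,\overline{[W_i,W_j]},\qquad [D_y,\phi_y]+\sum_k[P_k,Q_k]=0. \tag{2}$$

A field is *static* if it is independent of $x_3$, with $\phi_y=0$ and $A_3=\tan\beta\,\phi_3$. Static fields live on $M=\mathbb C\times(0,\infty)$, where $z=x_1+ix_2$. Set $\psi=-i\phi_3/\cos\beta$ and
$$\mathcal D_1=P_1+iP_2,\qquad \mathcal D_2=Q_1-iQ_2,\qquad \mathcal D_3=D_y+\psi .$$
For static fields, (2) consists of the real and imaginary parts of the *twisted extended Bogomolny equations*
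$$[\mathcal D_i,\mathcal D_j]=0,\qquad \mathfrak m(\mathcal D):=\sum_j[\mathcal D_j,\mathcal D_j^\dagger]=0. \tag{3}$$
Here $\mathcal D_j=\xi_j+\mathcal A_j$, where
$$\xi=(2\cos\beta\,\partial_{\bar z},\ \lambda\partial_z,\ \partial_y),\qquad \lambda=2\sin\beta .$$
Any three $\mathfrak g$-valued functions $\mathcal A_j$ come from a unique static field.

Two basic solutions are the *Nahm pole* and the *vacuum*:
$$\mathcal N=(0,\ f/y,\ -\rho/y),\qquad \mathcal V(c,\tau)=(0,c,\tau),\quad c,\tau\in\mathfrak h,\ \tau=\tau^*.$$
A solution *tends to* $\mathcal V$ if its translates by any sequence of points with $y\to\infty$ converge to $\mathcal V$ in $C^\infty_{loc}(\mathbb R^3)$, modulo gauge.

Fix a nonempty set $Z=\{z_1,\dots,z_N\}\subset\mathbb C$, and put $\ell(z)=\min(1,\operatorname{dist}(z,Z))$. A solution of (3) is **admissible** if the following hold for some $C,\epsilon>0$.

* **(A1)** For each $z_0\notin Z$, with $\ell=\ell(z_0)$, some gauge on $\{|z-z_0|<\ell/2,\ y<\ell\}$ has $y|\mathcal A-\mathcal N|\le C(y/\ell)^\epsilon$.
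* **(A2)** $|\psi|\le C(1+1/y)$.
* **(A3)** $\sup_z|\psi(z,y)|\to0$ as $y\to\infty$.

Condition (A1) is the Nahm pole condition away from the knots, imposed uniformly. No model solution is prescribed at the knots, and no vacuum is prescribed at infinity.

### 1.3 Opers

An *oper with knots in $Z$* consists of a holomorphic $\mathbf G$-bundle $E$ on $\mathbb C$, a holomorphic $\lambda$-connection $\nabla$, and a holomorphic reduction to $\mathbf B$. In local $\mathbf B$-frames we require
$$\nabla=\lambda\partial_z+\sum_ip_i(z)f_i+b(z),\qquad b\in\mathfrak b,\quad p_i\ne0\text{ off }Z. \tag{4}$$
The *weight* at $z_a$ is the dominant coweight $\kappa_a$ with $\alpha_i(\kappa_a)=\operatorname{ord}_{z_a}p_i$. It may be zero.

We use the normal form of Kostant [K] and Drinfeld–Sokolov [DS]. Over $\mathbb C\setminus Z$ there is a unique $\mathbf B$-frame, the *canonical frame*, in which
$$\nabla=\lambda\partial_z+f+q(z),\qquad q\in\ker\operatorname{ad}f^*.$$
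The change of frame from (4) is polynomial in $p_i^{\pm1}$, $b$ and their derivatives. By uniqueness, opers have no nontrivial automorphisms.

The oper is *bounded* if $q$ is bounded near $\infty$. It then has *type* $c\in\mathfrak h$ if the semisimple part of $f+q(\infty)$ is conjugate to $c$.

### 1.4 Results

**Theorem 1.** *Fix any $G$, $\beta$ and $Z$.*

*(a) Gauge classes of admissible solutions of (3) are in natural bijection with isomorphism classes of bounded opers with knots in $Z$.*

*(b) For each dominant coweight $\kappa$ there is a dilation-invariant model solution $\mathcal A^\kappa$. An admissible solution whose oper has weight $\kappa$ at $z_a$ equals $\mathcal A^\kappa(z-z_a,y)+O(y^{-7/8})$ near $(z_a,0)$, in a suitable gauge.*

*(c) An admissible solution whose oper has type $c$ tends to $\mathcal V(c,0)$.*

*(d) Suppose the roots take distinct nonzero values on $c$, and let $\tau=\tau^*\in\mathfrak h$ be arbitrary. Gauge classes of solutions that satisfy (A1) and (A2) and tend to $\mathcal V(c,\tau)$ are in bijection with bounded opers of type $c$. Part (b) holds for these solutions too.*

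Let $V=V_{\kappa_1}\otimes\dots\otimes V_{\kappa_N}$, where $V_\kappa$ is the irreducible representation of the Langlands dual group with highest weight $\kappa$.

**Theorem 2.** *Let $\beta\ne0$, and consider the admissible solutions with weights $\kappa_a$ and type $c$, modulo gauge.*

*(a) If $c$ is regular, they are in bijection with the joint eigenvalues of the inhomogeneous Gaudin algebra on $V$. There are at most $\dim V$ of them. There are exactly $\dim V$ for generic $(Z,c)$, and whenever $Z\subset\mathbb R$ and $c=c^*$.*

*(b) If $c=0$, their number is at most the number of irreducible summands of $V$. Equality holds for generic $Z$ and for all $Z\subset\mathbb R$.*

For $N$ strands coloured as for the Jones polynomial, this gives the $2^N$ solutions predicted in [GW].

Now let $x_3\in S^1$. A field on $S^1\times M$ is *asymptotically static* if it equals $(A^0,\phi^0)+\eta$, where $(A^0,\phi^0)$ is any static field and
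$$\eta\in L^4,\qquad \eta/y,\ \ D^0_\mu\eta,\ \ [\phi^0_\mu,\eta]\in L^2 .$$

**Theorem 3.** *An asymptotically static solution of (1) on $S^1\times M$ whose restriction to $x_3=0$ satisfies (A1)–(A3) is gauge equivalent to a static solution. Theorems 1 and 2 therefore classify and count these four-dimensional solutions.*

The number $\dim V$ is the trace that Chern–Simons theory assigns to the trivial braid. Our counts are unsigned. Nontrivial braids and other instanton sectors are not treated, so Witten's conjecture for general knots is not proved here.

## 2. Analytic tools

Call a triple $\mathcal D$ *integrable* if its three operators commute. For $g:M\to\mathbf G$ write $g\cdot\mathcal D=g\mathcal Dg^{-1}$.

A *metric* on $(E,\nabla)$ is a reduction to $G$ of the pullback of $E$ to $M$. In a holomorphic frame it is represented by a $\mathbf G$-valued function $g$ that converts frame components to unitary components. It defines the integrable triple $g\cdot(\xi_1,\nabla,\partial_y)$, up to gauge. Every integrable triple arises this way: $\mathcal D_1$ makes the bundle on each slice holomorphic, $\mathcal D_3$ identifies the slices, and $\mathcal D_2$ gives $\nabla$.

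Suppose a section $s$ of an associated Hermitian bundle satisfies $\mathcal D_js=0$ for all $j$. Then $\bar\xi_j|s|^2=-\langle\mathcal D_j^\dagger s,s\rangle$. Since $\sum\xi_j\bar\xi_j=\Delta$,
$$\Delta|s|^2=\sum_j|\mathcal D_j^\dagger s|^2-\langle\mathfrak ms,s\rangle,\qquad \big|d|s|^2\big|^2\le|s|^2\sum_j|\mathcal D_j^\dagger s|^2. \tag{5}$$

Put $\sigma(g)=\log(\operatorname{tr}g^*g/\dim\mathfrak g)$. This function is proper and nonnegative on $\mathbf G$, and it vanishes exactly on $G$. Apply (5) to $g$, viewed as a homomorphism from $\mathcal D$ to $g\cdot\mathcal D$. This gives the familiar inequality of Donaldson and Simpson, with operator norms on the right:
$$\Delta\sigma(g)\ge-\|\mathfrak m(\mathcal D)\|-\|\mathfrak m(g\cdot\mathcal D)\|. \tag{6}$$

**Lemma 4.** *Let $\mathcal D$ be integrable.*

*(a) Suppose $g$ is positive Hermitian and $g\cdot\mathcal D$ solves (3) on a unit ball. Given bounds on $|g|$ and on $\mathcal A$ with all its derivatives, one has $\|g-1\|_{C^k}\le C_k(\sup\sigma(g))^{1/4}$ on the concentric ball of radius $1/2$.*

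*(b) If $v\ge0$ and $-\Delta v\ge\|\mathfrak m(\mathcal D)\|$ on $M$, then there is a positive Hermitian $g:M\to\mathbf G$ such that $\sigma(g)\le v$ and $g\cdot\mathcal D$ solves (3).*

*Proof.* Regard $\phi_1,\phi_2,i\psi$ as connection components along a flat torus $T^3$. The $\mathcal D_j$ are then the $(0,1)$ derivatives for a constant orthogonal complex structure on $M\times T^3$, and (3) is the Hermitian Yang–Mills equation.

The Bando–Siu interior estimate ([BS, Prop. 1], [JW, Thm. C.1]) bounds all derivatives of a Hermitian Yang–Mills metric in terms of its $C^0$ distance from a controlled background. Also $|g-1|\le C\sigma(g)^{1/2}$. Interpolation gives (a).

Donaldson [Do] proved that the Dirichlet problem for $\Lambda F=0$ has a unique solution on any holomorphic bundle over a compact Kähler manifold with nonempty boundary. Apply this to the adjoint bundle on $\bar\Omega_k\times T^3$, where the smooth domains $\Omega_k\Subset M$ exhaust $M$, with boundary value $g_k=1$. The solution is $T^3$-invariant by uniqueness. It is $\mathbf G$-valued because it is the limit of Donaldson's heat flow, which preserves $G$-reductions.

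By (6) and the maximum principle, $\sigma(g_k)\le v$. Part (a) gives a convergent subsequence. ∎

We will use the following elementary fact: *the averages of a bounded subharmonic function $u$ on $\mathbb R^3$ over the balls $B_R(0)$ tend to $\sup u$.* Indeed, $u(x)$ is at most the average over $B_R(x)$, which differs by $o(1)$ from the average over $B_R(0)$. It has two consequences.

* **(S1)** The supremum is additive on bounded subharmonic functions on $\mathbb R^3$.
* **(S2)** A subharmonic function on $M$ that is bounded above and has $\limsup\le0$ at every point of $\{y=0\}$ is nonpositive. To see this, extend its positive part by zero.

**Lemma 5.** *Let $\mathcal V=\mathcal V(c,\tau)$. If $g:\mathbb R^3\to\mathbf G$ is bounded and positive Hermitian, and $g\cdot\mathcal V$ solves (3), then $g\cdot\mathcal V=\mathcal V$.*

*Proof.* Put $h=g^*g$. Let $k$ be a constant positive endomorphism of $\mathfrak g$ commuting with $c$ and $\tau$. By (5), $\operatorname{tr}(kh)=|gk^{1/2}|^2$ is subharmonic.

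Choose $x_n$ with $\operatorname{tr}h(x_n)\to\sup\operatorname{tr}h$. By Lemma 4(a), a subsequence of $g(x_n+\cdot)$ converges to some $g_\infty$. The strong maximum principle shows that $|g_\infty|^2$ is constant. By (5), $g_\infty$ therefore intertwines the adjoint operators as well. So $h_\infty=g_\infty^*g_\infty$ commutes with the three operators of $\mathcal V$ and with their adjoints. Hence $h_\infty$ is constant and commutes with $c$ and $\tau$.

Take $k=\delta h_\infty^{-1}$, with $\delta>0$ so small that $1-k$ is positive. Apply (S1) to $\operatorname{tr}h=\operatorname{tr}(kh)+\operatorname{tr}((1-k)h)$. It shows that $x_n$ is also a maximising sequence for $\operatorname{tr}(kh)$. Thus $\operatorname{tr}(h_\infty^{-1}h)\le\dim\mathfrak g$ everywhere. Since $\det(h_\infty^{-1}h)=1$, this forces $h=h_\infty$. ∎

## 3. Bounded opers near infinity

Fix a bounded oper of type $c$. Choose $c$ in its Weyl orbit so that its centraliser $\mathbf L$ is a standard Levi subgroup, with Lie algebra $\mathfrak l$. Let $f_L,\rho_L$ be the analogues of $f,\rho$ for $[\mathfrak l,\mathfrak l]$. Then $\zeta=\rho_L-\rho$ is central in $\mathfrak l$.

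**Lemma 6.** *There are two holomorphic frames of $E$ with the following properties.*

*Frame I is defined for large $|z|$ and differs from the canonical frame by a map holomorphic at $\infty$. In it,*
$$\nabla=\lambda\partial_z+c+f_L+b,\qquad b\in\mathfrak l,\quad b=O(z^{-1}),\quad b_d=O(z^{-d-1}).$$

*Frame II is defined on $\mathbb C$. In it, $\nabla=\lambda\partial_z+c+X$ with $X\in\mathfrak l$.*

*Components in the two frames are related by $s_{\rm I}=z^{-\rho}w(z)z^\nu s_{\rm II}$, where $\nu$ is a coweight and $w$ is $\mathbf L$-valued and holomorphic at $\infty$. The component of $X$ in the $m$-eigenspace of $\operatorname{ad}\nu$ is a polynomial of degree at most $-m-1$.*

*Proof.* **Step 1: reduction to $\mathbf L$.** Extend $E$ to $\mathbb P^1$ using the canonical frame. Let $\Gamma_k=H^0(\mathbb P^1,\operatorname{ad}E(k\infty))$ and $\Gamma=\bigcup\Gamma_k$. Since $q$ is bounded, $\nabla$ preserves each finite-dimensional space $\Gamma_k$.

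Let $S$ be the semisimple part of $\nabla$ on $\Gamma$. It is a derivation of the Lie bracket. It is also $\mathbb C[z]$-linear, because the identity $(\nabla-t)(zs)=z(\nabla-t)s+\lambda s$ shows that $z$ preserves generalised eigenspaces. Therefore $S=\operatorname{ad}\varsigma$ for some $\varsigma\in\Gamma$, and $\nabla\varsigma=0$.

For large $k$, the space $\Gamma_k$ surjects onto every fibre of $\operatorname{ad}E(k\infty)$. Hence $\varsigma$ is holomorphic at $\infty$ and semisimple at every point. On the fibre at $\infty$, $\nabla$ induces $\operatorname{ad}(f+q(\infty))$. So $\varsigma(\infty)$ is the semisimple part of $f+q(\infty)$.

The invariant polynomials of $\varsigma$ are constant, so $\varsigma$ is everywhere conjugate to $c$. The frames in which $\varsigma=c$ form a $\nabla$-invariant $\mathbf L$-bundle. The operator $\nabla'=\nabla-\varsigma$ is locally nilpotent on $\Gamma$.

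**Step 2: frame I.** The element $f+q(\infty)$ is regular, so its nilpotent part is $\mathbf L$-conjugate to $f_L$. Thus $\nabla'=\lambda\partial_z+f_L+O(z^{-1})$ in some $\mathbf L$-frame at $\infty$.

Let $\mathfrak s=\mathfrak l\cap\ker\operatorname{ad}f_L^*$, so that $\mathfrak l=[f_L,\mathfrak l]\oplus\mathfrak s$. Successive transformations $\exp(z^{-k}Y_k)$ bring $\nabla'$ formally to $\lambda\partial_z+f_L+b$, with $b\in z^{-1}\mathfrak s[[z^{-1}]]$.

Put $\theta=\min_{d\ge0}\operatorname{ord}_\infty(b_d)/(d+1)$, and suppose $\theta<1$. Conjugating by $z^{\theta\rho}$ gives
$$\nabla'=\lambda\partial_z+z^{-\theta}(f_L+b^0+\text{lower order}),\qquad 0\ne b^0\in\mathfrak s.$$
By Kostant's slice theorem, $f_L+b^0$ is not nilpotent. Let $s\in\mathfrak g$ be an eigenvector of its adjoint action with nonzero eigenvalue. Then $(\nabla')^ks$ has exact order $z^{-k\theta}$.

On the other hand, $s$ is a finite combination of elements of $\Gamma$ with Puiseux series as coefficients. Local nilpotence and the Leibniz rule show that $(\nabla')^ks$ has order at most $z^{C-k}$, with $C$ independent of $k$. This is a contradiction, so $\theta\ge1$. Stopping after sufficiently many of the transformations gives frame I.

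**Step 3: frame II.** In the components $z^\rho s_{\rm I}$ we have $\nabla'=\lambda\partial_z+O(z^{-1})$. Use this frame to extend the $\mathbf L$-bundle from $\mathbb C$ to $\mathbb P^1$ anew. By Grothendieck's theorem [G], the extension reduces to $\mathbf T$. This gives frame II, with $z^\rho s_{\rm I}=wz^\nu s_{\rm II}$.

It follows that $\operatorname{Ad}(z^\nu)X=O(z^{-1})$. Since $X$ is entire, this is the degree bound. ∎

When $c=0$ we may take $b=q$ in Step 2. So opers of type $0$ satisfy $q_d=O(z^{-d-1})$, which says that they have a regular singularity at infinity.

## 4. Existence

**Proposition 7.** *Take a bounded oper of type $c$, and let $\tau=\tau^*$ be central in $\mathfrak l$. There is a metric whose triple solves (3), satisfies (A1) and (A2), and tends to $\mathcal V(c,\tau)$. Away from $Z$, it is represented in the canonical frame by $(1+o(1))y^\rho$ as $y\to0$.*

*Proof.* Translate so that $0\in Z$. Let $r_a$ be the distance to $(z_a,0)$ and $r$ the distance to the origin. Write $F=\mathcal O(\omega)$ if $y^k|\partial^kF|\le C_k\omega$ for every $k\ge0$. Fix a large $R$. We first build a rough approximate solution, and then correct it using an explicit barrier.

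**Step 1: the region $y\le2$.** Put $\omega=\min(1,y/\ell(z))$.

For $|z|\ge R$, use $g_1=y^\rho$ in the canonical frame. Then
$$y(\mathcal A-\mathcal N)=\Big(0,\sum_d y^{d+1}q_d,0\Big)=\mathcal O(\omega).$$

For $|z|\le R+1$, choose a frame (4) with $p_i=\prod_a(z-z_a)^{\alpha_i(\kappa_a)}$, and use $g_2=y^\rho\prod_ar_a^{\kappa_a}$. The $\kappa_a$ are dominant, so $\operatorname{Ad}(g_2)b=\mathcal O(1)$. Also $y\,d\log r_a=\mathcal O(\omega)$. Hence
$$y\mathcal A=\Big(0,\ \sum_i\prod_a\Big(\frac{z-z_a}{r_a}\Big)^{\alpha_i(\kappa_a)}f_i,\ -\rho\Big)+\mathcal O(\omega).$$
This is $\mathcal O(1)$. Where $y\le2\ell(z)$, the unitary gauge transformation $\prod_a((z-z_a)/|z-z_a|)^{\kappa_a}$ turns it into $y\mathcal N+\mathcal O(\omega)$.

On the overlap, the two frames differ by $n(z)\prod_a(z-z_a)^{\kappa_a}$ with $n\in\mathbf N$. After the unitary transformation just used, the ratio of $g_1$ to $g_2$ is
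$$y^\rho ny^{-\rho}\prod_a(|z-z_a|/r_a)^{\kappa_a}=1+\mathcal O(y).$$
Interpolate by multiplying its logarithm by a cutoff in $|z|$. The resulting triple has $y\mathcal A=\mathcal O(1)$ in local gauges, and $y\mathcal A=y\mathcal N+\mathcal O(\omega)$ in one gauge on $\{y\le2\ell(z)\}$. Since $\mathfrak m(\mathcal N)=0$, we get $y^2\|\mathfrak m\|\le C\omega$.

**Step 2: the region $y\ge1$.** Work first with the $\mathbf L$-bundle and $\nabla'=\nabla-c$.

For $|z|\ge Ry$, use $g_3=y^{\rho_L}$ in frame I. Lemma 6 gives
$$y\mathcal A=(0,f_L,-\rho_L)+\mathcal O(y/r),$$
whose leading term is the Nahm pole of $\mathbf L$.

For $|z|\le2Ry$, use $g_4=r^{\nu+\zeta}$ in frame II. The degree bound on $X$ gives $y\mathcal A=\mathcal O(1)$. In this region $y/r$ is bounded below.

On the overlap, the ratio of $g_3$ to $g_4$ is
$$(y/z)^\rho\,w(z)\,(z/r)^\nu(y/r)^\zeta=\mathcal O(1).$$
Write it in polar form $ue^s$ in $\mathbf L$. Interpolate by $e^{\chi s}g_4$, where $\chi$ is a cutoff in $|z|/y$. The result has $y\mathcal A=\mathcal O(1)$ in local gauges, and $y^2\|\mathfrak m\|\le Cy/r$.

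Now restore $\nabla$ and multiply the metric by $e^{-\tau y}$. This adds the constant $(0,c,\tau)$ to $\mathcal A$. It leaves $\mathfrak m$ unchanged, because $c$, $c^*$ and $\tau$ are central in $\mathfrak l$. The triple now tends to $\mathcal V(c,\tau)$.

**Step 3: gluing.** On $1\le y\le2$, the ratio of the metrics from Steps 1 and 2 is bounded with all derivatives. This holds uniformly in $z$, because frame I and the canonical frame differ by a map holomorphic at $\infty$. Interpolate by polar decomposition, with a cutoff in $y$. We obtain an integrable triple $\mathcal D^0$ on $M$ with
$$\|\mathfrak m(\mathcal D^0)\|\le \frac C{y^2}\sum_a\frac y{r_a}+\frac Cy\,1_{\{y\le2\}}. \tag{7}$$

**Step 4: the barrier.** The function $t=y/r_a$ satisfies $\Delta t=-2t/r_a^2$ and $|dt|^2=(1-t^2)/r_a^2$. Therefore
$$-\Delta t^{1/2}=\frac{t^{1/2}}{y^2}\Big(t^2+\frac{1-t^2}4\Big)\ge\frac t{4y^2}.$$
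The function $(y/(1+y))^{1/2}$ is concave, and its second derivative is at most $-C^{-1}y^{-3/2}$ on $(0,2]$. So for large $C'$ the bounded function
$$v=C'\Big(\sum_a(y/r_a)^{1/2}+\big(y/(1+y)\big)^{1/2}\Big)$$
satisfies $-\Delta v\ge\|\mathfrak m(\mathcal D^0)\|$. Lemma 4(b) gives a solution $g\cdot\mathcal D^0$ with $\sigma(g)\le v$.

**Step 5: asymptotics.** For $y\le2$ we have $v\le C\omega^{1/2}$. Apply Lemma 4(a) on rescaled balls of radius comparable to $y$. This gives
$$g-1=\mathcal O(\omega^{1/8}), \tag{8}$$
which proves (A1), the bound (A2) for $y\le 2$, and the last assertion of the proposition.

For $y\ge2$, Lemma 4(a) bounds $g$ and its derivatives on unit balls, which completes (A2). Any sequence of translates with $y\to\infty$ then has a subsequence converging to a solution $g_\infty\cdot\mathcal V(c,\tau)$, with $g_\infty$ bounded and positive. By Lemma 5 this limit is $\mathcal V(c,\tau)$. ∎

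For $\tau=0$, the solution just constructed is admissible.

## 5. From solutions to opers

As in [GW] and [HM2], the Borel reduction comes from the sections that stay small at the boundary.

**Proposition 8.** *Let a solution satisfy (A1) and (A2), and let $(E,\nabla)$ be its holomorphic data. Over $\mathbb C\setminus Z$, the $\mathcal D_3$-parallel sections of $\operatorname{ad}E$ that stay bounded as $y\to0$ form a bundle of Borel subalgebras. This reduction extends over $Z$ and makes $(E,\nabla)$ a bounded oper. For some $\epsilon,y_0>0$, the metric is represented in the canonical frame by*
$$\big(1+O((y/\ell)^\epsilon)\big)\,y^\rho\qquad\text{for }y\le y_0\,\ell(z). \tag{9}$$

*Proof.* Assume $\epsilon<1$. Work in a box from (A1), rescaled so that $\ell=1$. All constants will be independent of the box.

**Step 1: a parallel frame.** We seek a solution of $\mathcal D_3S=0$ of the form $S=uy^\rho$, with $u=e^\eta$. The equation is
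$$y\partial_y\eta=[\rho,\eta]+J(\eta)\mathcal R,\qquad J(\eta)=\frac{\operatorname{ad}\eta}{e^{\operatorname{ad}\eta}-1},$$
where $\mathcal R=-(y\mathcal A_3+\rho)=O(y^\epsilon)$. Following Levinson's method, write it as
$$\eta_d(y)=y^d\int_{y_*}^yt^{-d-1}\big(J(\eta)\mathcal R\big)_d\,dt,$$
with $y_*=0$ for $d\le0$ and $y_*=y_0$ for $d\ge1$. For small $y_0$ this is a contraction in the norm $\sup_{y\le y_0}y^{-\epsilon}|\eta|$.

We obtain $u=1+O(y^\epsilon)$, depending continuously on $z$. So $S$ is a continuous frame of $E$. The reduction $F=S\mathbf B$ is the one described in the statement.

**Step 2: $F$ is a holomorphic oper structure.** Let $F_y$ be the smooth reduction of $E$ given by the constant subgroup $\mathbf B$ in our gauge at height $y$. Factor $u^{-1}=u_-u_+$, with $u_-$ in the opposite unipotent group and $u_+\in\mathbf B$. Both factors are $1+O(y^\epsilon)$. The frame
$$S_y=S\,(y^{-\rho}u_-y^\rho)=u_+^{-1}y^\rho$$
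lies in $F_y$ and converges uniformly to $S$ as $y\to0$.

The covariant derivative $\mathcal D_jF_y$ is a tensor with values in $\mathfrak g/\mathfrak b$. In the frame $S_y$ it equals $\operatorname{Ad}(y^{-\rho}u_+)\mathcal A_j$ modulo $\mathfrak b$, for $j=1,2$. The operator $\operatorname{Ad}(y^{-\rho})$ has norm $y$ on $\mathfrak g/\mathfrak b$. Hence
$$\mathcal D_1F_y=O(y^\epsilon),\qquad \mathcal D_2F_y=f+O(y^\epsilon).$$

Pass to the limit, as distributions in a holomorphic chart of $E/\mathbf B$. We find that $F$ is holomorphic and that $\nabla F=f$ in the frame $S$. Thus (4) holds with nonvanishing $p_i$. The stabiliser in $\mathbf B$ of $f\in\mathfrak g/\mathfrak b$ is $\mathbf N$. So $S$ differs from the canonical frame by an $\mathbf N$-valued function $n(z)$.

**Step 3: uniform bounds.** Fix $y_0$ small enough that $u$ is close to $1$. At height $y_0$, the functions $\mathcal A_1$, $\mathcal A_2$ and $S$ are bounded.

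On a small disc of fixed radius about $z_0$, the usual Cauchy transform argument gives a holomorphic frame that is $C^0$-close to $1$ and bounded in $W^{1,4}$. In this frame the matrix of $\nabla$ is holomorphic and bounded in $L^4$. It is therefore bounded on a smaller disc.

In the same frame, $F$ takes values near the base point of $\mathbf G/\mathbf B$. So it lifts to a bounded holomorphic $\mathbf B$-frame. This frame differs boundedly from $S$, so its $|p_i|$ are bounded above and below. By Cauchy's estimates, the change to the canonical frame is bounded at $z_0$, and so are $q(z_0)$ and $n(z_0)$.

Since $y^\rho ny^{-\rho}=1+O(y)$, undoing the rescaling gives (9) and $|q_d|\le C\ell^{-d-1}$. In particular, $q$ is bounded near $\infty$.

**Step 4: the knots.** By (A2), the metrics at heights $y_0\ell(z)$ and $1$ differ by a factor of at most $C\ell^{-C}$. The metric at height $1$ is smooth across $z_a$. By (9), the canonical frame therefore has polynomial growth relative to a holomorphic frame of $E$ at $z_a$. So it is meromorphic there.

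Since $\mathbf G/\mathbf B$ is projective, $F$ extends holomorphically over $z_a$. The form (4) persists by continuity. ∎

## 6. Proof of Theorem 1

### Parts (a) and (c)

Proposition 8 assigns an oper to each admissible solution. Proposition 7 shows that this assignment is onto.

Suppose two admissible solutions have isomorphic opers. Then they are $\mathcal D$ and $\mathcal D'=g\cdot\mathcal D$, where $g$ is induced by the isomorphism. By (6), $\sigma=\sigma(g)$ is subharmonic. From (9) and the $\mathcal D_3$ equation,
$$\sigma\le C(y/\ell)^\epsilon\ \text{ for }y\le y_0\ell,\qquad |\partial_y\sigma|\le2(\|\psi\|+\|\psi'\|). \tag{10}$$
So $\sigma$ is bounded on $\{y\le1\}$ outside any neighbourhood of $Z\times\{0\}$. By (A3),
$$\sup_z\sigma(z,y)=o(y)\qquad(y\to\infty). \tag{11}$$

Near a knot, (A2) and (10) give $\sigma\le C(1+|\log y|)$. Extend $\sigma$ by zero to $y\le0$. The extension is subharmonic off $Z\times\{0\}$. The mean value inequality on balls of radius $r_a/2$ improves the bound to $\sigma\le C(1+|\log r_a|)$.

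For each $\delta>0$, (S2) now applies to $\sigma-\delta(y+\sum_a1/r_a)$. Letting $\delta\to0$ gives $\sigma=0$. So $g$ is $G$-valued, which proves (a).

Every admissible solution is therefore one of those constructed in Proposition 7. This proves (c).

### Part (b)

Consider the oper $\lambda\partial_z+\sum z^{\alpha_i(\kappa)}f_i$, with $Z=\{0\}$. It is bounded, since each $q_d$ is a constant multiple of $z^{-d-1}$. Let $\mathcal A^\kappa$ be its admissible solution.

Pullback by $(z,y)\mapsto(sz,sy)$ with $s<1$ preserves admissibility. It also preserves the oper, up to conjugation by $s^{\rho+\kappa}$. By (a), $\mathcal A^\kappa$ is dilation invariant up to gauge. By (8), its metric near the origin is $g_\kappa=\gamma y^\rho r^\kappa$ with $\gamma=1+\mathcal O(\omega^{1/8})$.

Now take an admissible solution with weight $\kappa$ at $z_a=0$. A holomorphic $\mathbf T$-valued change of the frame used for $g_2$ gives
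$$\nabla=\lambda\partial_z+\sum_i z^{\alpha_i(\kappa)}f_i+b$$
near $0$. Use $g_\kappa$ as a metric in this frame. The resulting triple $\mathcal D'$ has coefficients
$$\mathcal A^\kappa+(0,\operatorname{Ad}(g_\kappa)b,0)=\mathcal A^\kappa+\mathcal O(1).$$
Hence $\|\mathfrak m(\mathcal D')\|\le C/y$.

Write the given solution as $g\cdot\mathcal D'$ with $g$ positive. By (8), $\sigma(g)$ is bounded on a small half-ball and tends to zero on its flat boundary, except possibly at the centre. By (6), $\sigma(g)-Cy^{1/2}$ is subharmonic for large $C$.

A single boundary point does not affect the maximum principle for bounded functions. So this function is dominated by a bounded harmonic function that vanishes on the flat boundary, and such a function is $O(y)$ near the centre. Thus $\sigma(g)\le Cy^{1/2}$ there. Lemma 4(a) gives $g-1=\mathcal O(y^{1/8})$, which proves (b).

### Part (d)

Here $\mathfrak l=\mathfrak h$, so Proposition 7 gives existence for every $\tau$. Proposition 8 assigns to each solution an oper, of some type $c'$. It remains to show that $c'$ is conjugate to $c$, and to prove (11), which was the only use of (A3) above.

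**The type.** If $\lambda=0$, the invariant polynomials of $\nabla$ are independent of $y$. They tend to those of $c$ as $y\to\infty$ and to those of $c'$ as $z\to\infty$. So $c$ and $c'$ are conjugate.

If $\lambda\ne0$, each slice carries a flat connection. Fix an irreducible representation and a ray $z=te^{i\vartheta}$. Along the ray, parallel sections satisfy $D_ts=\Psi s$, with $D_t$ unitary and $\Psi$ Hermitian. In the vacuum, $\Psi$ is the Hermitian part $\Psi_c$ of $-e^{i\vartheta}c/\lambda$. Let $m(c)$ be its top eigenvalue.

As the height of the slice tends to infinity, the eigenvalues of $\Psi$ converge uniformly to those of $\Psi_c$, and $D_t\Psi\to0$ uniformly. The function $\Lambda=(\log|s|)'=\langle\Psi s,s\rangle/|s|^2$ satisfies
$$\Lambda'=2|(\Psi-\Lambda)s|^2/|s|^2+o(1).$$
Fix a small $\delta>0$. On a high slice, $\Lambda'>0$ whenever $\Lambda=m(c)-\delta$. A section starting at a top eigenvector therefore keeps $\Lambda>m(c)-\delta$. So the largest exponential growth rate along the ray is within $\delta$ of $m(c)$.

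By (A2), this rate is independent of the slice. By (9), it can be computed in the canonical frame. There the connection matrix converges as $t\to\infty$, so the rate is $m(c')$.

Thus $m(c)=m(c')$ in every irreducible representation. It follows that $\Psi_c$ and $\Psi_{c'}$ are Weyl conjugate for every $\vartheta$. One Weyl element works for infinitely many directions, and this element carries $c$ to $c'$.

**Sublinear growth.** Let $g$ intertwine two solutions with the same oper, and put $u(y)=\sup_z\log|g|$. By (10), $u$ is finite and Lipschitz for $y\ge1$.

Take $y_n\to\infty$, and choose points $x_n$ at height $y_n$ with $\log|g(x_n)|\ge u(y_n)-1/n$. The maps $g(x_n+\cdot)/|g(x_n)|$ are uniformly bounded on each horizontal slab. Use gauges in which both solutions converge to $\mathcal V(c,\tau)$. By the $\mathcal D_1$ and $\mathcal D_3$ equations, a subsequence converges locally uniformly to an endomorphism $\gamma$ of $\mathfrak g$ that commutes with the three operators of the vacuum.

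This limit is bounded and holomorphic on each slice, so it is independent of $z$. It therefore commutes with $\operatorname{ad}c$. The hypothesis on $c$ makes $\operatorname{ad}\tau$ a polynomial in $\operatorname{ad}c$. So $\gamma$ is independent of $y$ as well.

Hence $\limsup_{y\to\infty}(u(y)-u(y-1))\le0$, which gives (11). ∎

## 7. Proof of Theorem 2

For $\lambda\ne0$, the operator $\nabla/\lambda$ is an ordinary connection. An oper on a punctured disc extends to the form (4) with weight $\kappa$ exactly when it has a regular singularity with residue class $-\kappa-\rho$ and trivial monodromy [FFR, §2.3]. The extension is unique, because an isomorphism between nonsingular connections extends over a puncture.

Our opers of weights $\kappa_a$ and type $c$ are therefore the monodromy-free opers of [FFR] with these residues and with leading term $c/\lambda$ at infinity. For $c=0$, the remark after Lemma 6 shows that they are the monodromy-free opers with a regular singularity at infinity.

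We now apply two known algebraic theorems.

* For regular $c$, Feigin, Frenkel and Rybnikov identify these opers with the joint eigenvalues of the inhomogeneous Gaudin algebra on $V$. The spectrum is simple for real parameters and for generic parameters [FFR, Lemma 2 and Corollaries 5–6].
* For $c=0$, Rybnikov identifies these opers with the joint eigenvalues of the Gaudin algebra on the space of highest weight vectors of $V$. The spectrum is simple for real $Z$ and for generic $Z$ [R, §3].

Theorem 1(a) now gives Theorem 2. ∎

**Example.** Take $G=SO(3)$, $k_a=\alpha(\kappa_a)$ and $c=\operatorname{diag}(c_0,-c_0)\ne0$. In frame II we have $\nabla=\lambda\partial_z+c$, and the Borel reduction is a rational map to $\mathbb P^1$. Solutions thus correspond to pairs of coprime monic polynomials $u_1,u_2$ with
$$\lambda(u_1'u_2-u_1u_2')+2c_0u_1u_2=2c_0\prod_a(z-z_a)^{k_a}.$$
For $\lambda\neq0$, the roots $w_j\notin Z$ of $u_2$ satisfy the Bethe equations
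$$\frac{2c_0}\lambda+\sum_a\frac{k_a}{w_j-z_a}=\sum_{l\ne j}\frac2{w_j-w_l}.$$
Generically there are exactly $\prod_a(k_a+1)$ solutions.

## 8. Proof of Theorem 3

We use a Weitzenböck argument of the kind introduced for $\beta=0$ in [MW] and [HM4].

Let $X_a$ run over the eight operators $D_y,\phi_y,P_k,Q_k$, and put $F_{ab}=[X_a,X_b]$. The system (2) consists of seven real linear equations $e(F)=0$. Expanding the squares gives, for any skew array $F$,
$$|e(F)|^2=\sum_{a<b}|F_{ab}|^2+\mathcal T(F).$$
Here $\mathcal T$ is a constant linear combination of the Pontryagin densities
$$T_{abcd}=\langle F_{ab},F_{cd}\rangle-\langle F_{ac},F_{bd}\rangle+\langle F_{ad},F_{bc}\rangle .$$

Let $F'$ be obtained from $F$ by setting to zero the entries that involve $P_3$ or $\phi_y$. Subtracting the identities for $F$ and $F'$ gives
$$|e(F)|^2=|e(F')|^2+|F-F'|^2+\mathcal T'(F), \tag{12}$$
where $\mathcal T'$ contains only those $T_{abcd}$ that involve $P_3$ or $\phi_y$.

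For a static field, $P_3=\cos\beta\,\partial_3$ and $\phi_y=0$. So $F=F'$ and $\mathcal T'=0$. By the Chern–Simons transgression formula, a compactly supported change of the fields changes each $T_{abcd}$ by a compactly supported divergence. Hence $\int\mathcal T'=0$ for every compactly supported perturbation of a static field.

Choose compactly supported cutoffs $0\le\chi_n\le1$ that equal $1$ on an exhaustion and satisfy $|d\chi_n|\le C/y$. Let $F_n$ belong to $(A^0,\phi^0)+\chi_n\eta$. The hypotheses on $\eta$ give $F_n-F\to0$ in $L^2$. Since $e(F)=0$, (12) yields
$$\int|F_n-F_n'|^2\le\int|e(F_n)|^2\longrightarrow0.$$

So $F=F'$, which says that $P_3$ and $\phi_y$ commute with all the $X_a$. In particular $|\phi_y|$ is constant, and $\phi_y/y\in L^2$ forces $\phi_y=0$.

On the cover $\mathbb R\times M$, choose the gauge that has $P_3=\cos\beta\,\partial_3$ and agrees with the given gauge at $x_3=0$. In this gauge the field is a static admissible solution. The holonomy of $P_3/\cos\beta$ around $S^1$ is an automorphism of that solution, and hence of its oper. It is therefore trivial, so the gauge descends to $S^1\times M$.

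Finally, static solutions that are gauge equivalent on $S^1\times M$ are gauge equivalent on $M$, by restriction to $x_3=0$. ∎
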